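\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\otilde}{\widetilde{O}}

\begin{document}
\title{Sharp Directed Isoperimetry on the Hypergrid\\ and an $O(\sqrt d)$ Monotonicity Tester}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Black, Chakrabarty, and Seshadhri (STOC 2023) proved a robust directed Talagrand inequality for functions $f:[n]^d\to\{0,1\}$, with a loss of $\log n$. They conjectured a version for weighted influences, up to powers of $\log n$. We prove a common strengthening of both statements with no loss in $n$ or $d$.

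For monotonicity testing, the best previous bound for arbitrary $n$ was $\eps^{-2}d^{1/2+o(1)}$ queries (FOCS 2023). We give one-sided testers that make $O(\eps^{-2}\sqrt d)$ adaptive queries, or $O(\eps^{-2}\sqrt d\log(d/\eps))$ non-adaptive queries, for every $n$. Both bounds are new even for the hypercube. We also show that the logarithm is necessary: for every $n\ge2$ and $d^{-1/2+\Omega(1)}\le\eps\le\eps_0$, the non-adaptive one-sided query complexity is $\Theta(\eps^{-2}\sqrt d\log d)$.
\end{abstract}

\section{Introduction}

Let $[n]=\{1,\dots,n\}$, and order the hypergrid $[n]^d$ coordinatewise. A \emph{violation} of $f:[n]^d\to\{0,1\}$ is a pair $x\preceq y$ with $f(x)>f(y)$, and $f$ is monotone if it has none. Let $\eps_f$ be the smallest fraction of values that must be changed to make $f$ monotone. Given $\eps$ and query access to $f$, a tester must accept monotone functions and reject functions with $\eps_f\ge\eps$, each with probability at least $2/3$. It is \emph{one-sided} if it never rejects a monotone function, and \emph{non-adaptive} if it chooses all its queries in advance.

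On the hypercube ($n=2$), Khot, Minzer, and Safra~\cite{KMS} gave a non-adaptive one-sided tester with $\otilde(\eps^{-2}\sqrt d)$ queries. This was extended to hypergrids at the cost of a factor $n^3$ in~\cite{BKKM} and a factor $n$ in~\cite{BCSa}. Black, Chakrabarty, and Seshadhri~\cite{BCSb} then obtained $\eps^{-2}d^{1/2+O(1/\log\log d)}$ queries for all $n$. Non-adaptive one-sided testers need $\Omega(\sqrt d)$ queries~\cite{FLN}, and arbitrary testers need $\Omega(d^{1/2-c})$ for every $c>0$~\cite{CCCPS}. The exponent is therefore settled, and the following question remains.

\begin{center}\emph{Does monotonicity testing need more than $O(\sqrt d)$ queries, and if so, how many more?}\end{center}

\paragraph{Directed isoperimetric theorems.} These testers are analyzed through inequalities that bound $\eps_f$ by the size of the violating boundary of $f$. The robust directed Talagrand inequality of~\cite{KMS} holds on the hypercube with an absolute constant~\cite{PRW}. Its hypergrid version, the main theorem of~\cite{BCSa}, loses a factor of $\log n$. A stronger form, which discounts long edges, is conjectured in Section~8 of that paper.

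\begin{center}\emph{Do these inequalities hold on every hypergrid with an absolute constant?}\end{center}

\subsection{Main results}

We begin with the influences defined in~\cite{BCSa}. Write $x^{i\to b}$ for $x$ with its $i$th coordinate replaced by $b$. The \emph{augmented hypergrid} has an edge between $x$ and $x^{i\to b}$ for all $i$ and $b\neq x_i$. A $0/1$ coloring $\chi$ of the edges \emph{charges} each violated edge to the endpoint whose $f$-value equals its color.

\begin{definition}[Thresholded and weighted influence]
Let $B$ be the set of $b$ such that the edge $\{x,x^{i\to b}\}$ is violated and charged to $x$. Set
\[
\Phi_{f,\chi}(x;i)=\one[B\ne\emptyset],\qquad \Psi_{f,\chi}(x;i)=\sum_{b\in B}\frac1{|b-x_i|}.
\]
Let $\Phi_{f,\chi}(x)$ and $\Psi_{f,\chi}(x)$ be the sums of these quantities over $i\in[d]$.
\end{definition}

\begin{theorem}\label{thm:iso}
There is an absolute constant $c>0$ such that, for every $f:[n]^d\to\{0,1\}$ and every coloring $\chi$,
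\[
\E_x\sqrt{\textstyle\sum_{i=1}^d\min\{1,\Psi_{f,\chi}(x;i)\}}\ \ge\ c\,\eps_f .
\]
In particular, $\E_x\sqrt{\Phi_{f,\chi}(x)}\ge c\,\eps_f$ and $\E_x\sqrt{\Psi_{f,\chi}(x)}\ge c\,\eps_f$.
\end{theorem}

The first consequence removes the $\log n$ from Theorem~1.4 of~\cite{BCSa}. The second proves their conjecture, which asked only for $\Omega(\eps_f/\log^{O(1)}n)$. The theorem is tight up to the constant. Indeed, let $f$ depend only on $x_1$, and vanish exactly when $k<x_1\le 2k$, where $2k\le n$. Then $\eps_f=k/n$ and the left side is at most $2k/n$.

Our testers come from a second inequality, which reduces the problem to one dimension. For a Boolean step function $F$ on an interval, let $\dist(F)$ be the minimum of $\int|F-m|$ over nondecreasing Boolean functions $m$. A \emph{chain} is a nondecreasing map $\Gamma:[0,1]\to[n]^d$.

\begin{theorem}\label{thm:chain}
There is a distribution over chains $\Gamma$, depending only on $n,d,\eps$, such that every $f$ with $\eps_f\ge\eps$ satisfies $\E\,\dist(f\circ\Gamma)\ge c\,\eps^2/\sqrt d$. Here $c>0$ is an absolute constant.
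\end{theorem}

\begin{theorem}\label{thm:test}
For all $n,d$ and $0<\eps\le1/2$, monotonicity of $f:[n]^d\to\{0,1\}$ has
\begin{enumerate}
\item an adaptive one-sided tester making $O(\eps^{-2}\sqrt d)$ queries, and
\item a non-adaptive one-sided tester making $O(\eps^{-2}\sqrt d\log(d/\eps))$ queries.
\end{enumerate}
\end{theorem}

\paragraph{The logarithm is necessary.} One might hope to reach $O(\eps^{-2}\sqrt d)$ without adaptivity. With one-sided error this is impossible.

\begin{theorem}\label{thm:lower}
There is an absolute constant $\eps_0>0$ with the following property. Fix $\gamma>0$, let $d$ be large enough in terms of $\gamma$, and let $n\ge2$ and $d^{-1/2+\gamma}\le\eps\le\eps_0$. Then every non-adaptive one-sided tester on $[n]^d$ makes $\Omega_\gamma(\eps^{-2}\sqrt d\log d)$ queries.
\end{theorem}

In this range the non-adaptive one-sided complexity is thus $\Theta(\eps^{-2}\sqrt d\log d)$, and adaptivity saves at least a factor of order $\log d$ for one-sided testers.

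\subsection{Challenges}

\noindent{\bf Challenge \#1, sorting.} The proof in~\cite{BCSa} follows the influences as the function is sorted in one direction after another. It handles only lines whose two halves are already sorted, and the reduction to that case costs $\log n$. As its authors point out, sorting can also bring violations closer together and so increase the weighted influence.

\smallskip\noindent{\bf Challenge \#2, the many scales.} Earlier analyses isolate a nearly regular subgraph of violated edges and choose a walk length to suit it. Isolating one scale already costs logarithmic factors. To avoid them, the contributions of all scales must be added together.

\subsection{Main Ideas}

\paragraph{Searching instead of sorting.} We keep the tracker functions and the hybrid argument of~\cite{BCSa}, but replace sorting by binary search with random pivots. This operator outputs a monotone function, and it compares positions $a$ and $b$ with probability $1/(|a-b|+1)$. These are essentially the weights in $\Psi$. We also encode the coloring by auxiliary Boolean functions and apply the same operator to them, so no explicit recoloring is needed.

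\paragraph{Smoothing along a chain.} Theorem~\ref{thm:chain} does not use a Talagrand inequality. We average $f$ along a random upward walk to get a real-valued function close to $f$. A directed $L^2$ Poincar\'e inequality shows that this function has a large negative gradient. We then bound the squared negative gradient by the distance to monotonicity of $f$ along the walk. The ballot theorem lets us treat all jump sizes at once.

\paragraph{One forest for all scales.} The lower bound uses halfspaces with a few negative weights, of one of $\Theta(\log d)$ magnitudes. We charge the chance of finding a violation to the edges of a single spanning forest on the queries. Each edge makes a substantial contribution at only a bounded number of magnitudes.

\subsection{Related Work}

Testers with $\otilde(d/\eps)$ queries go back to~\cite{GGLRS,DGLRRS}. The latter paper reduces the problem to axis-parallel lines, which have average distance $\Omega(\eps/d)$; Theorem~\ref{thm:chain} is an analogue for chains. The link with directed isoperimetry was found in~\cite{CS}. Our passage from tracker functions to $\eps_f$ is a variant of the random restriction argument of~\cite{KMS,PRW}. Binary search was used to test monotonicity in~\cite{EKKRV}.

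Ferreira Pinto~\cite{Fer} proved a directed $L^2$ Poincar\'e inequality on $[0,1]^d$ through a directed heat equation, and used it to test Lipschitz functions. Fei and Ferreira Pinto~\cite{FF} proved the hypercube version. Section~\ref{sec:poincare} follows their proof, including the positivity of the cross terms, and supplies the one-dimensional estimate needed for hypergrids.

Our non-adaptive tester uses Levin's work investment strategy, as in~\cite{BRY}. That paper also shows that adaptivity saves a factor $\log(1/\eps)$ in two dimensions. In high dimension, adaptivity was known to help under a promise, for example for halfspaces~\cite{CSTW}. Counting coordinates along a spanning forest is the idea behind the $\Omega(\sqrt d)$ lower bound of~\cite{FLN}.

\section{Preliminaries}

Norms and inner products on $[n]^d$ refer to the uniform probability measure. We write $s_+=\max\{s,0\}$ and $w(a,b)=1/(|a-b|+1)$.

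\subsection{The search operator}

Let $\omega$ be a uniformly random ordering of $[n]$. Call $b\ne a$ an \emph{ancestor} of $a$ if $b$ comes first in $\omega$ among the integers between $a$ and $b$, inclusive. This has probability $w(a,b)$.

\begin{definition}
For a real function $h$ on an interval of $[n]$, define $\Pi_\omega h$ recursively. Let the pivot $z$ be the element of the interval that comes first in $\omega$. Replace $h(a)$ by $\min\{h(a),h(z)\}$ for $a<z$, and by $\max\{h(a),h(z)\}$ for $a>z$. Then recurse on the two sides of $z$.
\end{definition}

\begin{claim}\label{clm:search}
The operator $\Pi_\omega$ maps Boolean functions to Boolean functions, and satisfies the following.
\begin{enumerate}
\item[(a)] $\Pi_\omega h$ is monotone, and it equals $h$ if $h$ is monotone.
\item[(b)] If $h\le h'$, then $\Pi_\omega h\le\Pi_\omega h'$.
\item[(c)] $\E_\omega\sum_a\Pi_\omega h(a)=\sum_a h(a)$.
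\item[(d)] If $\Pi_\omega h(a)>h(a)$, then some ancestor $b<a$ has $h(b)\ge\Pi_\omega h(a)$. If $\Pi_\omega h(a)<h(a)$, then some ancestor $b>a$ has $h(b)\le\Pi_\omega h(a)$.
\item[(e)] $\E_\omega\sum_a|\Pi_\omega h(a)-\Pi_\omega h'(a)|\le\sum_a|h(a)-h'(a)|$.
\end{enumerate}
\end{claim}

\begin{proof}
Parts (a)--(d) are proved by induction on the length of the interval. For (a), the first step puts all values left of $z$ at or below $h(z)$ and all values right of $z$ at or above it, and the recursion creates no new values on either side. Part (b) holds because minima and maxima preserve order.

For (c), the first step changes the sum by
\[
\sum_{a>z}(h(z)-h(a))_+-\sum_{a<z}(h(a)-h(z))_+ .
\]
When we average over $z$, each pair appears once with each sign. Given $z$, the orderings of the two sides are still uniform.

For (d), we show that $\Pi_\omega h(a)$ is at most the maximum of $h$ over $a$ and its ancestors to the left. The other statement is symmetric. If $z\neq a$, the ancestors of $a$ are $z$ and the ancestors of $a$ within its own side. If $z>a$, the first step only lowers values on that side. If $z<a$, it replaces $h$ there by $\max\{h,h(z)\}$, and $z$ is a left ancestor. Induction finishes both cases.

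Finally, (b) gives $|\Pi_\omega h-\Pi_\omega h'|\le\Pi_\omega\max\{h,h'\}-\Pi_\omega\min\{h,h'\}$, so (e) follows from (c).
\end{proof}

On the hypergrid, take independent orderings $\omega_1,\dots,\omega_d$. Let $\Pi^i$ apply $\Pi_{\omega_i}$ to every line in direction $i$. For $S\subseteq[d]$, let $\Pi^S$ apply the operators $\Pi^i$, $i\in S$, in increasing order of $i$. Call a function \emph{$S$-monotone} if it is monotone in each direction of $S$. By (b), $\Pi^i$ preserves monotonicity in the other directions. Hence $\Pi^Sg$ is always $S$-monotone, and $\Pi^S$ fixes $S$-monotone functions. By (e), $\Pi^S$ is an $L^1$ contraction in expectation.

For Boolean $g$, let $\eps_S(g)$ be its distance to the nearest $S$-monotone Boolean function.

\begin{claim}\label{clm:sub}
We have $\E\|g-\Pi^Sg\|_1\le2\eps_S(g)$. If $R=S_1\cup\dots\cup S_k$, then $\eps_R(g)\le2\sum_\ell\eps_{S_\ell}(g)$.
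\end{claim}

\begin{proof}
If $m$ is a nearest $S$-monotone function, then $\|g-\Pi^Sg\|_1\le\|g-m\|_1+\|\Pi^Sm-\Pi^Sg\|_1$. This gives the first bound. For the second, let $P_\ell=\Pi^{S_\ell}$, with fresh randomness for each $\ell$. The function $P_k\cdots P_1g$ is $R$-monotone, and contraction gives
\[
\E\|g-P_k\cdots P_1g\|_1\le\E\|g-P_kg\|_1+\E\|g-P_{k-1}\cdots P_1g\|_1 .
\]
Iterate, and apply the first bound.
\end{proof}

\subsection{The undirected Talagrand inequality}

We use the robust form of Talagrand's inequality from~\cite{KMS}, which is also restated in Section~2.1 of~\cite{BCSa}. Let $g$ be a Boolean function on a hypercube whose edges are colored $0$ or $1$. Let $I(S)$ count the edges at the vertex $S$ that have color $g(S)$ and across which $g$ changes. Then $\E\sqrt{I(S)}=\Omega(\Pr[g=0]\Pr[g=1])$, with an absolute constant.

\begin{fact}\label{fact:tal}
Let $g$ and $h_i$ $(i\in R)$ be Boolean functions of $S\subseteq R$, where $h_i(S)$ does not depend on whether $i\in S$. Then, for an absolute constant $C_0$,
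\[
\Pr_S[g(S)\ne g(R\setminus S)]\le C_0\,\E_S\sqrt{\textstyle\sum_{i\in R}|g(S)-h_i(S)|}.
\]
\end{fact}

To deduce this, give each edge in direction $i$ the color $1-h_i$, so that $I\le\sum_i|g-h_i|$. The left side is at most $2\min_b\Pr[g=b]\le4\Pr[g=0]\Pr[g=1]$.

\subsection{Poisson processes}

Let $\nu$ be a finite measure on a space $J$. Consider a Poisson process of arrivals with marks in $J$ and intensity $dt\otimes\nu$. Let $\eta_t$ be the multiset of marks that have arrived by time $t$. Given $\eta_t$, their arrival times are independent and uniform in $[0,t]$. Write $M_t(\phi)=\sum_{j\in\eta_t}\phi(j)-t\int\phi\,d\nu$.

\begin{fact}[\cite{LP}]\label{fact:poisson}
For integrable $\phi:J\to\mathbb C$, we have $\E\prod_{j\in\eta_t}(1+\phi(j))=\exp(t\int\phi\,d\nu)$. For bounded $\phi$, we have $\E|M_t(\phi)|^2=t\int|\phi|^2d\nu$, and every square-integrable $G(\eta_t)$ satisfies Mecke's formula
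\[
\E[G(\eta_t)M_t(\phi)]=t\int\phi(j)\,\E[G(\eta_t+j)-G(\eta_t)]\,d\nu(j).
\]
\end{fact}

\begin{fact}[\cite{Tak,Asm}]\label{fact:queue}
Let $\phi\ge0$ be bounded, with $\rho=\int\phi\,d\nu<1$, and let $X_t=\sum_{j\in\eta_t}\phi(j)$.
\begin{enumerate}
\item[(a)] (Ballot theorem, with time reversed.) $\Pr[X_t-X_s\le t-s\text{ for all }s\in[0,t]\mid\eta_t]=(1-X_t/t)_+$.
\item[(b)] (Pollaczek--Khinchine.) The variable $\sup_{s\ge0}(X_s-s)$ is zero with probability $1-\rho$, and has mean $\int\phi^2d\nu/(2(1-\rho))$.
\end{enumerate}
\end{fact}

\section{From Influences to Tracker Functions}

Fix $f$ and $\chi$. For $R\subseteq[d]$, put
\[
T_R=\E_x\sqrt{\textstyle\sum_{i\in R}\min\{1,\Psi_{f,\chi}(x;i)\}} .
\]
This section proves that the tracker functions $S\mapsto\Pi^Sf(x)$ vary little when $T_R$ is small.

\begin{theorem}\label{thm:tracker}
For uniformly random $S\subseteq R$, we have $\E_{S,\omega}\|\Pi^Sf-\Pi^{R\setminus S}f\|_1\le\sqrt2\,C_0T_R$.
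\end{theorem}

\subsection{The potential drop on a line}

Fix $F:[n]\to\{0,1\}$. A \emph{constraint} consists of a weight $\tau\ge0$ and two finite families $\cL,\cU$ of Boolean functions on $[n]$. A point $a$ \emph{breaks} the constraint if $F(a)>l(a)$ for some $l\in\cL$, or $F(a)<l(a)$ for some $l\in\cU$. Given finitely many constraints, let $W(a)$ be the total weight of those that $a$ breaks. Let $W^\omega(a)$ be the same quantity after $\Pi_\omega$ has been applied to $F$ and to every function in every family.

\begin{lemma}\label{lem:line}
Let $B_a\subseteq[n]\setminus\{a\}$ be sets such that every violation $(a,b)$ of $F$ has $b\in B_a$ or $a\in B_b$. Put $\psi(a)=\min\{1,\sum_{b\in B_a}w(a,b)\}$. Define $h^\omega(a)=\Pi_\omega F(a)$ if $B_a$ contains an ancestor of $a$, and $h^\omega(a)=F(a)$ otherwise. Then both
\[
\E_\omega\sum_a\sqrt{W(a)+|F(a)-h^\omega(a)|}\qquad\text{and}\qquad
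\E_\omega\sum_a\sqrt{W^\omega(a)+|\Pi_\omega F(a)-h^\omega(a)|}
\]
are at most $\sum_a\sqrt{W(a)+\psi(a)}$.
\end{lemma}

\begin{proof}
A union bound gives $\Pr[h^\omega(a)\ne F(a)]\le\psi(a)$, so the first bound is Jensen's inequality. For the second, write $\Pi=\Pi_\omega$ and $h=h^\omega$. All sums run over $[n]$. We first show that every Boolean $g\le F$ satisfies
\begin{equation}\label{eq:charge}
\E_\omega\sum(\Pi g)(1-h)\le\sum g\psi .
\end{equation}
Let $g'=g\cdot\one[\psi<1]$. By Claim~\ref{clm:search}(b,c), replacing $g$ by $g'$ lowers the left side by at most $\sum(g-g')$. It lowers the right side by exactly that amount. So we may assume that $\psi<1$ wherever $g=1$.

Suppose that $\Pi g(a)=1$ and $h(a)=0$. Then $\Pi F(a)=1\neq h(a)$, so $B_a$ contains no ancestor of $a$ and $F(a)=h(a)=0$. Hence $g(a)=0$. By Claim~\ref{clm:search}(d), some ancestor $b<a$ has $g(b)=1$. The pair $(b,a)$ is a violation of $F$ and $b\notin B_a$, so $a\in B_b$. The expected number of such points $a$ is therefore at most $\sum_bg(b)\sum_{a\in B_b}w(a,b)=\sum g\psi$. This proves~\eqref{eq:charge}.

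Now fix $t>0$. Select each constraint independently with probability $1-e^{-t\tau}$, where $\tau$ is its weight. Let $g$ be the pointwise minimum of $F$ and of all members of the families $\cL$ of the selected constraints. Then $\E_g\,g=Fe^{-tW}$. By Claim~\ref{clm:search}(b), $\Pi g$ is at most the minimum of the images of these functions, so $\E_g\,\Pi g\le(\Pi F)e^{-tW^\omega}$. Therefore
\begin{align*}
\E_\omega\sum(\Pi F)e^{-t(W^\omega+1-h)}
&\ge\E_g\E_\omega\sum(\Pi g)\bigl(1-(1-e^{-t})(1-h)\bigr)\\
&\ge\E_g\sum g\bigl(1-(1-e^{-t})\psi\bigr)
\ \ge\ \sum Fe^{-t(W+\psi)} .
\end{align*}
The second step uses Claim~\ref{clm:search}(c) and~\eqref{eq:charge}. The third uses $e^{-t\psi}\le1-\psi+\psi e^{-t}$, which holds by convexity.

Subtract this inequality from $\E_\omega\sum\Pi F=\sum F$, and integrate using
$\sqrt s=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-ts})t^{-3/2}dt$. We obtain
\[
\E_\omega\sum(\Pi F)\sqrt{W^\omega+|\Pi F-h|}\le\sum F\sqrt{W+\psi}.
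\]
The setting is invariant under complementing all functions, reflecting $[n]$, and exchanging $\cL$ with $\cU$. So the same inequality holds with the prefactors $1-\Pi F$ and $1-F$. Adding the two completes the proof.
\end{proof}

\subsection{The hybrid argument: Proof of Theorem~\ref{thm:tracker}}

Fix $S\subseteq R$. We process the directions of $R$ in increasing order and maintain the following Boolean functions on $[n]^d$:
\begin{itemize}
\item a current function $F$, initially $f$;
\item a function $h_j$ for each processed direction $j$;
\item for each unprocessed direction $j$ and each pair $a\ne b$, a function $m_{j,a,b}=m_{j,b,a}$ that does not depend on the $j$th coordinate.
\end{itemize}
Say that $x$ \emph{pays for} $b$ in direction $j$ if
\[
b>x_j\ \text{ and }\ F(x)>m_{j,x_j,b}(x),\qquad\text{or}\qquad b<x_j\ \text{ and }\ F(x)<m_{j,x_j,b}(x).
\]
The function $m_{j,a,b}$ has the same value at both ends of the corresponding edge. So, whatever these functions are, one endpoint pays for each violated edge of $F$ in direction $j$.

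Initially, let $m_{j,a,b}(x)$ be $1-\chi(e)$ if the edge $e=\{x^{j\to a},x^{j\to b}\}$ is violated, and otherwise the value of $f$ at the lower endpoint of $e$. Then each point pays for exactly the edges charged to it.

Let $N$ be a random set containing each $b\ne x_j$ independently with probability $w(x_j,b)$. Define
\[
\Lambda_j(x)=2\Pr_N[x\text{ pays for some }b\in N\text{ in direction }j].
\]
If $s$ is the sum of $w(x_j,b)$ over all $b$ that $x$ pays for, then
\begin{equation}\label{eq:lambda}
\min\{1,s\}\le2(1-e^{-s})\le\Lambda_j(x)\le2\min\{1,s\}.
\end{equation}
Our potential is
\[
\E_x\sqrt{\sum_{j\text{ processed}}|F(x)-h_j(x)|+\sum_{j\text{ unprocessed}}\Lambda_j(x)} .
\]
By~\eqref{eq:lambda}, its initial value is at most $\sqrt2\,T_R$.

To process direction $i$, first define $h_i$ on each line in direction $i$ to be the function $h^{\omega_i}$ of Lemma~\ref{lem:line}, where $B_a$ is the set of values that the $a$th point pays for in direction $i$. Discard the functions $m_{i,a,b}$. Then, if $i\in S$, apply $\Pi^i$ to every maintained function except $h_i$. The same ordering is used on all lines, so $m_{j,a,b}$ remains independent of the $j$th coordinate.

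On a line in direction $i$, the terms of the potential with $j\ne i$ form a function $W$ as in Lemma~\ref{lem:line}. A processed direction $j$ contributes a constraint of weight $1$ with $\cL=\cU=\{h_j\}$. For an unprocessed direction $j$, the coordinate $x_j$ is constant on the line. Each outcome of $N$ contributes a constraint whose weight is twice its probability, with
\[
\cL=\{m_{j,x_j,b}:b\in N,\ b>x_j\},\qquad\cU=\{m_{j,x_j,b}:b\in N,\ b<x_j\}.
\]
Also $\psi\le\Lambda_i$ by~\eqref{eq:lambda}, and $\omega_i$ is independent of the functions before this round. So the expected potential does not increase: use the first bound of Lemma~\ref{lem:line} if $i\notin S$, and the second if $i\in S$.

At the end, $F=\Pi^Sf$. Writing $h_i^S$ for the final value of $h_i$, we have shown that
\[
\E_\omega\E_x\sqrt{\textstyle\sum_{i\in R}|\Pi^Sf(x)-h^S_i(x)|}\le\sqrt2\,T_R\qquad\text{for every }S\subseteq R.
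\]
For fixed $\omega$, the function $h_i^S$ does not depend on whether $i\in S$. It was created before that choice was used, and afterwards only operators $\Pi^j$ with $j>i$ acted on it. Apply Fact~\ref{fact:tal} for each $x$ and $\omega$, and average. \qed

\section{Recovering the Distance to Monotonicity: Proof of Theorem~\ref{thm:iso}}

Let $M$ be the least nonnegative number such that $\eps_R(f)\le MT_R$ for all $R\subseteq[d]$. It is finite, because $T_R=0$ forces $f$ to be $R$-monotone.

Fix $R$. Assign its elements independently and uniformly to sixteen parts $S_1,\dots,S_{16}$, and let $g_\ell=\Pi^{S_\ell}f$. Since $g_\ell$ is $S_\ell$-monotone, Claim~\ref{clm:sub} gives
\[
\eps_R(f)\le\|f-g_1\|_1+\eps_R(g_1)\le\|f-g_1\|_1+2\sum_{\ell=2}^{16}\|g_1-g_\ell\|_1 .
\]
We take expectations. By Claim~\ref{clm:sub} and Jensen's inequality,
\[
\E\|f-g_1\|_1\le2\,\E\,\eps_{S_1}(f)\le2M\,\E\,T_{S_1}\le2M\,T_R/\sqrt{16}.
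\]
Given $S_1\cup S_\ell$, the set $S_1$ is a uniformly random subset of it. Since $T_{S_1\cup S_\ell}\le T_R$, Theorem~\ref{thm:tracker} gives $\E\|g_1-g_\ell\|_1\le\sqrt2\,C_0T_R$.

Thus $\eps_R(f)\le(M/2+30\sqrt2\,C_0)T_R$ for every $R$. It follows that $M\le60\sqrt2\,C_0$, and the case $R=[d]$ is the theorem. The two consequences hold because $\min\{1,\Psi_{f,\chi}(x;i)\}$ is at most both $\Phi_{f,\chi}(x;i)$ and $\Psi_{f,\chi}(x;i)$. \qed

\section{A Directed Poincar\'e Inequality on the Hypergrid}\label{sec:poincare}

For $u:[n]^d\to\mathbb R$, define
\[
\cE_i(u)=\E_x\sum_{b>x_i}w(x_i,b)\bigl(u(x)-u(x^{i\to b})\bigr)_+^2,\qquad\cE(u)=\sum_i\cE_i(u).
\]

\begin{theorem}\label{thm:poincare}
There is a monotone $u^*:[n]^d\to\mathbb R$ with $\|u-u^*\|_2^2\le2\cE(u)$.
\end{theorem}

\begin{proof}
The gradient of $\cE_i$ is $2L_iu$, where
\[
L_iu(x)=\sum_{b>x_i}w(x_i,b)\bigl(u(x)-u(x^{i\to b})\bigr)_+-\sum_{b<x_i}w(x_i,b)\bigl(u(x^{i\to b})-u(x)\bigr)_+ .
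\]
Grouping terms by edges shows that $\langle L_iu,u\rangle=\cE_i(u)$, and that $\langle L_iu,m\rangle\le0$ if $m$ is monotone in direction $i$.

By Claim~\ref{clm:search}(d), $|u-\Pi^iu|$ at a point is at most the largest amount by which that point and one of its ancestors violate monotonicity. Hence $\E_\omega\|u-\Pi^iu\|_2^2\le2\cE_i(u)$. Taking $m=\Pi^iu$ for a suitable $\omega$ gives
\[
\cE_i(u)\le\langle L_iu,u-m\rangle\le\|L_iu\|_2\sqrt{2\cE_i(u)},\qquad\text{so}\qquad\cE_i(u)\le2\|L_iu\|_2^2 .
\]

Next, $\langle L_iu,L_ju\rangle\ge0$ for $i\neq j$. This inner product is a positively weighted sum over rectangles in directions $i$ and $j$. A rectangle with corner values $u_{00},u_{10},u_{01},u_{11}$ contributes
\[
\bigl[(u_{00}-u_{10})_+-(u_{01}-u_{11})_+\bigr]\cdot\bigl[(u_{00}-u_{01})_+-(u_{10}-u_{11})_+\bigr].
\]
Each factor is zero or has the sign of $u_{00}-u_{10}-u_{01}+u_{11}$, so the product is nonnegative. With $L=\sum_iL_i$, we conclude that $\cE(u)\le2\|Lu\|_2^2$ for every $u$.

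The map $L$ is Lipschitz, so $\dot u_t=-Lu_t$ has a solution with $u_0=u$. Along it, $\frac d{dt}\cE(u_t)=-2\|Lu_t\|_2^2\le-\cE(u_t)$. While the energy is positive,
\[
-\frac d{dt}\sqrt{\cE(u_t)}=\frac{\|Lu_t\|_2^2}{\sqrt{\cE(u_t)}}\ge\frac{\|\dot u_t\|_2}{\sqrt2},
\]
and the flow stops if the energy reaches zero. So the trajectory has length at most $\sqrt{2\cE(u)}$. Its limit $u^*$ has zero energy and is therefore monotone.
\end{proof}

\section{Random Chains: Proof of Theorem~\ref{thm:chain}}

\subsection{Negative gradients force violations}

We first work with an arbitrary Poisson process. Let $F$ be a measurable Boolean function of finite multisets in $J$, and write $F_t=F(\eta_t)$. Let $D$ be the expected value of $\dist$ for the function $t\mapsto F_t$ on $[0,3]$. The average decrease in $F$ caused by an extra mark $j$ is
\[
\alpha(j)=\int_1^2\E[F(\eta_t)-F(\eta_t+j)]\,dt .
\]

\begin{lemma}\label{lem:poisson}
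$\int\alpha_+^2\,d\nu\le800\,D$.
\end{lemma}

\begin{proof}
Let $A=\int\alpha_+^2d\nu$, and assume $A>0$. Mecke's formula gives, for bounded real $\phi$,
\begin{equation}\label{eq:mecke}
\int\phi\alpha\,d\nu=-\int_1^2\frac{\E[F_tM_t(\phi)]}{t}\,dt .
\end{equation}
With $\phi=\alpha_+$, Cauchy--Schwarz gives $A\le\sqrt A$, so $A\le1$. Set $\delta=1/28$, and let $A'=\int_{\alpha>\delta A}\alpha^2d\nu$. We show that $D\ge\delta^2A$.

\medskip\noindent\emph{Case 1, $A'\ge A/2$.} Take $\phi=\frac\delta2\,\alpha\,\one[\alpha>\delta A]$. Then $\rho=\int\phi\,d\nu\le1/2$. Let $X_t$ be as in Fact~\ref{fact:queue}, and let $Z_t=t-X_t$. This process rises at unit speed, jumps only downward, and tends to infinity. Define
\[
G_t=\sup_{s\le t}Z_s-\inf_{s\ge t}Z_s\ge0,\qquad
P_t=\one\bigl[Z_t=\sup_{s\le t}Z_s\bigr],\qquad Q_t=\one\bigl[Z_t=\inf_{s\ge t}Z_s\bigr].
\]
The supremum and the infimum are continuous and piecewise linear in $t$, with slopes $P_t$ and $Q_t$ almost everywhere. A nondecreasing Boolean function $m$ on $[1,2]$ is almost everywhere equal to $\one[t>\theta]$ for some $\theta\in[1,2]$. Thus $\int_1^2m(P-Q)\,dt=G_2-G_\theta\le G_2$. Choose $m$ to be the restriction of the monotone function nearest to $t\mapsto F_t$. Since $|P-Q|\le1$,
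\begin{equation}\label{eq:upper}
\E\int_1^2F_t(P_t-Q_t)\,dt\le D+\E G_2 .
\end{equation}

By the ballot theorem, $\E[P_t\mid\eta_t]\ge1-X_t/t$. The variable $Q_t$ depends only on arrivals after time $t$, so $\E[Q_t\mid\eta_t]=1-\rho$. Hence
\[
\E[F_t(P_t-Q_t)]\ge\E[F_t(\rho-X_t/t)]=-\E[F_tM_t(\phi)]/t .
\]
By~\eqref{eq:mecke}, the left side of~\eqref{eq:upper} is at least $\int\phi\alpha\,d\nu=\delta A'/2$.

Each of $\sup_{s\le2}Z_s-Z_2$ and $Z_2-\inf_{s\ge2}Z_s$ is stochastically dominated by $\sup_{s\ge0}(X_s-s)$, the former by time reversal. So Fact~\ref{fact:queue}(b) gives $\E G_2\le2\int\phi^2d\nu=\delta^2A'/2$. Therefore $D\ge\delta(1-\delta)A'/2\ge\delta^2A$.

\medskip\noindent\emph{Case 2, $A'<A/2$.} Put $r=\delta^2A$ and $\phi=\frac{\alpha}{\delta A}\one[0<\alpha\le\delta A]$. Then $0\le\phi\le1$, and
\[
\int\phi^2d\nu\le\frac1r,\qquad\int\alpha\sin\phi\,d\nu\ge\frac12\int\alpha\phi\,d\nu\ge\frac1{4\delta}=7 .
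\]
Fix $t\in[1,2]$. Let $V$ be the product of $e^{\mathrm i\phi(j)}$ over the marks $j$ that arrive during $(t-r,t]$. Then $|V|=1$, and $V$ is independent of $F_{t-r}$. Its mean $\kappa$ satisfies
\[
|\kappa|=\exp\Bigl(-r\int(1-\cos\phi)\,d\nu\Bigr)\ge e^{-1/2}>\tfrac12 .
\]
Let $h=\frac rt(e^{\mathrm i\phi}-1)$. Given $\eta_t$, each mark arrives during $(t-r,t]$ independently with probability $r/t$. So
\[
H:=\kappa^{-1}\E[V\mid\eta_t]=e^{-t\int h\,d\nu}\prod_{j\in\eta_t}(1+h(j)).
\]
Write $s=t\int|h|^2d\nu$, so that $s\le r^2\int\phi^2d\nu\le r$. Fact~\ref{fact:poisson} gives $\E H=1$, $\E|H|^2=e^s$, and $\E[H\overline{M_t(h)}]=\E|M_t(h)|^2=s$. Consequently
\[
\E|H-1-M_t(h)|^2=e^s-1-s\le r^2 .
\]

Now $\kappa^{-1}\E[(F_t-F_{t-r})V]=\E[F_tH]-\E F_{t-r}$. By the last display, the imaginary part of this number is within $r$ of $\frac rt\E[F_tM_t(\sin\phi)]$. Its modulus is at most $2\,\E|F_t-F_{t-r}|$. Integrating over $t$ and using~\eqref{eq:mecke},
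\[
7r\le r\int\alpha\sin\phi\,d\nu\le r+2\,\E\int_1^2|F_t-F_{t-r}|\,dt\le r+2(2D+r).
\]
The last step compares $F$ with the nearest monotone $m$, for which $\int_1^2|m(t)-m(t-r)|\,dt\le r$. Hence $D\ge r=\delta^2A$.
\end{proof}

\subsection{The chain distribution}

Divide $[0,1)^d$ into $n^d$ equal cells, and regard $f$ as a function that is constant on each cell. Set
\[
p=\frac{\eps}{400\sqrt d},\qquad v_0=\frac{\eps}{100nd},\qquad J=[d]\times[v_0,1).
\]
Let $\nu$ have density $p/v$ on each copy of $[v_0,1)$. A mark $j=(i,v)$ moves a point $y\in[0,1)^d$ up to the point $j\cdot y$, by multiplying $1-y_i$ by $1-v$. These moves commute, so a multiset $\eta$ of marks defines a point $\eta\cdot y$.

\begin{definition}
Choose $Y_0\in[0,1)^d$ uniformly, and let $Y_t=\eta_t\cdot Y_0$. For $s\in[0,1]$, let $\Gamma(s)$ be the cell containing $Y_{3s}$.
\end{definition}

\begin{claim}\label{clm:tv}
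For $t\le2$, the law of $Y_t$ is within total variation distance $\eps/100$ of the uniform distribution.
\end{claim}

\begin{proof}
The coordinates of $Y_t$ are independent. Fix one, and let $B=\prod(1-v)$, the product over the marks of that coordinate in $\eta_t$. Given $B$, one minus this coordinate is uniform on $(0,B]$. Put $N=1/B-1$, and let primes denote independent copies. The squared $L^2$ norm of the coordinate's density is
\[
\E\frac{\min\{B,B'\}}{BB'}=1+\E\min\{N,N'\}\le1+\bigl(\E\sqrt N\bigr)^2 .
\]
Expand $N=\prod(1+\frac v{1-v})-1$ and use subadditivity of the square root. This gives $\sqrt N\le\prod\bigl(1+\sqrt{v/(1-v)}\bigr)-1$, so
\[
\E\sqrt N\le\exp\Bigl(tp\int_0^1\frac{dv}{\sqrt{v(1-v)}}\Bigr)-1\le e^{2\pi p}-1\le7p .
\]
The $\chi^2$-divergence of $Y_t$ from uniform is thus at most $(1+49p^2)^d-1\le64p^2d$. The total variation distance is at most half its square root, which is at most $4p\sqrt d=\eps/100$.
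\end{proof}

\subsection{Completing the proof}

Write $F_t=f(Y_t)$, and let $D=3\,\E\,\dist(f\circ\Gamma)$. This is the expected distance of $t\mapsto F_t$ on $[0,3]$, now also averaged over $Y_0$. Define
\[
U(y)=\int_1^2\E f(\eta_t\cdot y)\,dt,
\]
and let $u(x)$ be the average of $U$ over the cell $x$.

\begin{claim}\label{clm:close}
$\|f-u\|_2^2\le2D+3\eps/100$.
\end{claim}

\begin{proof}
Since $f$ is Boolean and $0\le U\le1$, we have $\|f-u\|_2^2\le\|f-u\|_1=\int_1^2\Pr[F_0\ne F_t]\,dt$. Fix $t\in[1,2]$. By Claim~\ref{clm:tv},
\[
\Pr[F_0\ne F_t]=2\Pr[F_0>F_t]+\E F_t-\E F_0\le2\Pr[F_0>F_t]+\eps/100 .
\]
The same claim and the Markov property give $\Pr[F_0>F_t]\le\Pr[F_s>F_{s+t}]+\eps/100$ for every $s\in[0,1)$. If $F_s>F_{s+t}$, every monotone function differs from $F$ at $s$ or at $s+t$. The intervals $[0,1)$ and $[t,t+1)$ are disjoint, so $\int_0^1\Pr[F_s>F_{s+t}]\,ds\le D$.
\end{proof}

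\begin{claim}\label{clm:energy}
$\cE(u)\le800D/p+\eps/100$.
\end{claim}

\begin{proof}
Let $y$ lie in the cell $x$, and let $z\in[\frac{b-1}n,\frac bn)$ with $b>x_i$. Then $n\,w(x_i,b)\le\min\{n,1/(z-y_i)\}$. Jensen's inequality therefore gives
\[
\cE(u)\le\E_y\sum_i\int_{y_i}^1\bigl(U(y)-U(y^{i\to z})\bigr)_+^2\min\Bigl\{n,\frac1{z-y_i}\Bigr\}\,dz .
\]
Substitute $z=y_i+v(1-y_i)$, so that $dz/(z-y_i)=dv/v$. The range $v<v_0$ contributes at most $dnv_0=\eps/100$. The rest contributes at most
\[
\frac1p\,\E_y\int\bigl(U(y)-U(j\cdot y)\bigr)_+^2\,d\nu(j).
\]
For fixed $y$, consider $F(\eta)=f(\eta\cdot y)$. Because the moves commute, $U(y)-U(j\cdot y)$ equals the quantity $\alpha(j)$ of Lemma~\ref{lem:poisson}. Apply that lemma and average over $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Let $u^*$ be the monotone function given by Theorem~\ref{thm:poincare}. Rounding $u^*$ at $1/2$ gives a monotone Boolean function, so $\|f-u^*\|_2^2\ge\eps/4$. By the two claims,
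\[
\frac\eps4\le2\|f-u\|_2^2+4\cE(u)\le4D+\frac{3200D}p+\frac\eps{10}.
\]
Hence $D=\Omega(p\eps)=\Omega(\eps^2/\sqrt d)$.
\end{proof}

\section{The Testers and Their Analysis: Proof of Theorem~\ref{thm:test}}

Let $\mu=c\,\eps^2/\sqrt d$ be the bound in Theorem~\ref{thm:chain}. Both testers reject only when they see a violation, so they are one-sided. Assume $\eps_f\ge\eps$. For a sampled chain, write $F=f\circ\Gamma$ and $\Delta=\dist(F)$. Then $\E\Delta\ge\mu$.

\subsection{The adaptive tester}

One trial runs as follows.
\begin{enumerate}
\item Sample $\Gamma$ and a uniform $s\in[0,1]$. Query $F(s)$, and set $I=[0,1]$.
\item Query $F$ at the midpoint $z$ of $I$. Reject if $z$ and $s$ form a violation.
\item Replace $I$ by its left half if $F(z)=1$, and by its right half otherwise.
\item If $s\in I$, return to Step 2. Otherwise end the trial.
\end{enumerate}
The successive intervals depend only on $F$. Each round therefore halves the probability that $s\in I$, and a trial makes at most $3$ queries in expectation.

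If continued forever, the intervals would shrink to a point $\theta$. A point $s>\theta$ is discarded at a midpoint $z<s$ with $F(z)=1$. A point $s<\theta$ is discarded at a midpoint $z>s$ with $F(z)=0$. So, outside a null set, the trial rejects whenever $F(s)\ne\one[s>\theta]$. This has probability at least $\Delta$.

Run $k=\lceil3/\mu\rceil$ independent trials, and stop and accept if they would need more than $30k$ queries. The probability of accepting is at most $e^{-3}+1/10<1/3$.

\subsection{The non-adaptive tester}

Let $K=\lceil\log_2(2/\mu)\rceil$. For each $k\in[K]$, sample $\lceil16\cdot2^{-k}/\mu\rceil$ independent chains, and query each at $2^{k+2}$ uniformly random times. Reject if there is a violation. This takes $O(K/\mu)$ queries.

By continuity, there is a $\theta$ for which the ones of $F$ before $\theta$ and the zeros of $F$ after $\theta$ have equal measure. Each of these sets has measure at least $\Delta/2$. If $\Delta>2^{-k}$, then $2^{k+2}$ samples hit both with probability at least $1-2e^{-2}\ge1/2$.

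Since $\Delta\le2^{-K}+\sum_{k=1}^K2^{1-k}\one[\Delta>2^{-k}]$, we have $\sum_k2^{-k}\Pr[\Delta>2^{-k}]\ge\mu/4$. The rejection probabilities of the sampled chains therefore add up to at least $2$. By independence, the tester accepts with probability at most $e^{-2}<1/3$. \qed

\section{The Lower Bound: Proof of Theorem~\ref{thm:lower}}

\subsection{The hard functions}

Map $x\in[n]^d$ to the set $z(x)=\{i:x_i>n/2\}$. This map preserves order. For uniform $x$, each $i$ lies in $z(x)$ independently with the same probability, which is in $[1/2,2/3]$.

Let $\sigma=C\eps\sqrt d$, where $C\ge1$ is an absolute constant chosen below, and put $\eps_0=1/C$. Then $d^\gamma\le\sigma\le\sqrt d$. Let $\mathcal S$ be the set of powers of $4$ in $[\sigma^{1/3},\sigma^{2/3}]$, so that $|\mathcal S|=\Omega(\gamma\log d)$.

Choose $\lambda\in\mathcal S$ uniformly, and let $k=\lceil\sigma^2/\lambda^2\rceil$. Choose a uniform $k$-subset $K\subseteq[d]$ and an independent uniform $\Theta\in[-\sqrt d,\sqrt d]$. Define
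\[
\ell(z)=|z|-\lambda|z\cap K|,\qquad\theta=\E_x\,\ell(z(x))+\Theta,\qquad f(x)=\one[\ell(z(x))>\theta].
\]
For large $d$, we have $\sigma^{2/3}\le k\le2\sigma^2/\lambda^2\le d/2$.

\begin{claim}
If $C$ is large enough, every such $f$ has $\eps_f\ge\eps$.
\end{claim}

\begin{proof}
Let $N$ and $B$ be the variables $|z(x)\setminus K|$ and $|z(x)\cap K|$, each minus its mean. Then $f=1$ exactly when $(\lambda-1)B<N-\Theta$.

The standard deviation of $N$ lies in $[\sqrt d/3,\sqrt d/2]$. By the Berry--Esseen theorem, $|N-\Theta|\le\sigma/8$ with probability at least $c_1\sigma/\sqrt d$, for an absolute $c_1>0$ and large $d$. The standard deviation of $B$ is at least $\sqrt{2k}/3$. By the same theorem, each of the events $B>\sqrt k/4$ and $B<-\sqrt k/4$ has probability at least $1/4$.

Fix the coordinates outside $K$ so that $|N-\Theta|\le\sigma/8$. Since $(\lambda-1)\sqrt k/4\ge\sigma/8$, the restriction $g$ of $f$ has mean in $[1/4,3/4]$. It is also nonincreasing. For every monotone Boolean $m$, Harris's inequality gives $\E[gm]\le\E g\,\E m$, so
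\[
\Pr[g\ne m]\ge\E g\,(1-\E m)+(1-\E g)\,\E m\ge1/4 .
\]
Thus $\eps_f\ge c_1\sigma/(4\sqrt d)$, and $C=\max\{1,4/c_1\}$ suffices.
\end{proof}

\subsection{Counting the chances of a violation}

A partial function with no violation extends to a monotone function. So a one-sided tester can reject only if it queries a violation. It therefore suffices to show that any fixed set of $q\le d^2$ queries contains a violation with probability at most
\begin{equation}\label{eq:goal}
o(1)+O_\gamma\Bigl(\frac{\eps^2q}{\sqrt d\log d}\Bigr).
\end{equation}
(The claimed lower bound is $o(d^2)$, so larger $q$ need not be considered.)

Let $Q$ be the image of the query set under $z$. A violation gives sets $z\subsetneq z'$ in $Q$ with $\ell(z)>\theta\ge\ell(z')$. Writing $s=|z'\setminus z|$, this requires $|K\cap(z'\setminus z)|>s/\lambda$. Put $L=\lceil18/\gamma\rceil$. Call the pair \emph{short} if $s\le L\lambda$, and \emph{long} otherwise.

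\paragraph{Long pairs.} Let $h=\lceil s/\lambda\rceil\ge L$. Given $\lambda$, a long pair is a violation with probability at most
\[
\binom sh\Bigl(\frac kd\Bigr)^h\le\Bigl(\frac{e\lambda k}d\Bigr)^h\le\Bigl(\frac{2e}\lambda\Bigr)^L=O_\gamma(d^{-6}).
\]
There are at most $d^4$ pairs, so long pairs contribute $o(1)$.

\paragraph{Short pairs.} We use two shifted systems of slabs. For $\xi\in\{0,1\}$, cut the real line into half-open slabs at the points $L\lambda(3m+\xi)$, $m\in\mathbb Z$. For a short pair, the interval $(|z|,|z'|]$ contains at most one multiple of $L\lambda$. So $|z|$ and $|z'|$ lie in a common slab for at least one value of $\xi$. Moreover, $4(3m+\xi)\equiv\xi\pmod3$, so for fixed $\xi$ the slabs for $\lambda$ refine those for $4\lambda$.

Fix $\xi$. Let $G_\lambda$ be the graph on $Q$ that joins two sets if their Hamming distance is at most $L\lambda$ and their sizes lie in a common slab. Then $G_\lambda\subseteq G_{4\lambda}$. For a component $X$ of $G_\lambda$, let $U_X$ be the set of coordinates on which the members of $X$ do not all agree. Let $u_\lambda=\sum_X|U_X|$.

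\begin{claim}\label{clm:forest}
$\sum_{\lambda\in\mathcal S}u_\lambda/\lambda\le\frac43Lq$.
\end{claim}

\begin{proof}
Choose nested spanning forests of the graphs $G_\lambda$, extending each one to the next. Every coordinate of $U_X$ changes along some edge of the tree spanning $X$. So $u_\lambda$ is at most the total Hamming length of the forest for $\lambda$. An edge first added at scale $\lambda_0$ has length at most $L\lambda_0$, and hence contributes at most $L\lambda_0\sum_{\lambda\ge\lambda_0}1/\lambda\le\frac43L$ to the sum. Fewer than $q$ edges are added in all.
\end{proof}

Fix $\lambda$ and a component $X$, and let $h_X=|K\cap U_X|$. If $h_X=0$, then $X$ contains no violation. Otherwise, the values of $\ell$ on $X$ lie in an interval of length at most $3L\lambda+\lambda h_X\le4L\lambda h_X$, and a violation requires $\theta$ to fall in this interval. Given $K$, that has probability at most $2L\lambda h_X/\sqrt d$. Since $\E h_X=k|U_X|/d$, the component contains a violation with probability at most
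\[
\frac{2L\lambda}{\sqrt d}\cdot\frac{k|U_X|}d\le\frac{4LC^2\eps^2}{\sqrt d}\cdot\frac{|U_X|}\lambda .
\]
Sum over the components and the two values of $\xi$, and average over $\lambda\in\mathcal S$. By Claim~\ref{clm:forest}, some short pair is a violation with probability $O\bigl(L^2\eps^2q/(|\mathcal S|\sqrt d)\bigr)$. This proves~\eqref{eq:goal} and the theorem. \qed

\section{Towards the Exact Adaptive Complexity}

We do not know whether $O(\sqrt d)$ is optimal for adaptive testers at constant $\eps$. The best lower bound we are aware of is $\Omega(d^{1/2-c})$ for every $c>0$~\cite{CCCPS}. Theorem~\ref{thm:lower} also leaves two cases open. It says nothing about non-adaptive testers with two-sided error, and it does not cover $\eps\le d^{-1/2+o(1)}$. Once $\eps$ is well below $d^{-1/2}$, the $O((d/\eps)\log(d/\eps))$-query tester of~\cite{BRY} is better than ours.

\end{document}
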